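# Minimum energy and the steady state of boundary driven lattice gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stationary measure of a lattice gas kept out of equilibrium by reservoirs. The rates are arbitrary within the class of gradient exclusion processes reversible for the Bernoulli measures, and the reservoir densities need not be close to each other. In dimensions $d\le3$ we determine this measure asymptotically in total variation. It is the local equilibrium measure times a Gaussian factor, whose exponent is given by the value function of an infinite horizon minimum energy problem (Theorem 2.2). This yields the central limit theorem and the long range correlations predicted by fluctuating hydrodynamics. It also yields the finite entropy correction predicted by Derrida, Lebowitz and Speer. For $d\ge4$ the Gaussian factor does not exist. The proof combines a strict subsolution of the Riccati equation with a compactness argument in Fock space.

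## 1 Introduction

We study the relation between a control problem and a probability measure. The control problem asks for the least energy needed to move a diffusive system from its stationary profile, at time $-\infty$, to a given profile at time $0$. The measure is the steady state of the underlying particle system.

Macroscopic fluctuation theory [3, 4] predicts that the first determines the second. With this motivation Acquistapace and Gozzi [1] analysed the linear-quadratic minimum energy problem and its non-standard Riccati equation. For a nonlinear system, that problem should govern the typical fluctuations of the steady state, and in particular its long range correlations. The main goal here is to prove this, starting from the microscopic dynamics.

For gradient lattice gases the law of large numbers in the steady state is known [8, 9]. Stationary fluctuations were obtained for models with an exact structure, such as the simple exclusion process [16, 18] and the zero-range process [12]. Jara and Menezes [14] treated non-equilibrium fluctuations on finite time intervals in $d\le3$. Their bound on the relative entropy with respect to local equilibrium is of order $1$, $\log N$, $N$ for $d=1,2,3$. Their method was applied in [11] to the steady state of a reaction-diffusion model, under a smallness condition.

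Less is known about the measure itself. For one-dimensional simple exclusion, its entropy agrees to leading order with that of local equilibrium [2]. Derrida, Lebowitz and Speer [7] computed the correction of order one by a formal expansion. Bodineau and Dagallier [6] approximated the same measure by a Gaussian perturbation of a product measure when the reservoir densities are close.

Our main result describes the whole steady state in $d\le 3$, without solvability or smallness assumptions. To our knowledge the central limit theorem is new for nonlinear boundary driven exclusion processes, and the total variation and entropy statements are new even for simple exclusion in $d=2,3$. We do not treat non-gradient rates.

### 1.1 Plan of the paper

Section 2 contains the model, the control problem and the main theorem. In Section 3 we replace the steady state by an auxiliary density and prove an energy estimate for it. In Section 4 we pass to the limit. Section 5 gives an example. The Appendix contains the lattice inequalities and an exponential law of large numbers.

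## 2 The problem and the main results

### 2.1 The lattice gas

Let $\Omega=(0,1)\times\mathbb T^{d-1}$ and $\Omega_N=\{1,\dots,N-1\}\times(\mathbb Z/N\mathbb Z)^{d-1}$. A bond is a pair $b=(x,x')$ with $x'=x+e_i$. The configuration $\eta^b$ is obtained from $\eta$ by exchanging $\eta_x,\eta_{x'}\in\{0,1\}$.

**Hypothesis 2.1.**

(i) The rates $c_b(\eta)$ are strictly positive, have finite range, and do not depend on $\eta_x,\eta_{x'}$. They are invariant under the translations and symmetries of $\mathbb Z^d$.

(ii) There are local functions $h_i$, with translates $h_{i,x}$, such that $c_b(\eta)(\eta_x-\eta_{x'})=h_{i,x}-h_{i,x'}$.

(iii) The reservoir density $\alpha:\partial\Omega\to(0,1)$ is smooth.

The generator on $\{0,1\}^{\Omega_N}$ is
$$Lg=N^2\sum_bE^{\rm res}[c_b\nabla_bg],\qquad \nabla_bg(\eta)=g(\eta^b)-g(\eta).$$
Here $E^{\rm res}$ averages the variables $\eta_z$, $z\notin\Omega_N$. They are independent, with mean equal to the value of $\alpha$ at the boundary point nearest to $z/N$. The chain is irreducible, and $\mu_N$ denotes its stationary measure.

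Let $D(\rho)$ be the mean of $c_b$ under the Bernoulli measure of density $\rho$, and let $\Phi'=D$. Averaging (ii) under a slowly varying product measure shows that $h_i$ has mean $\Phi(\rho)$, up to a constant which we take to be zero. The stationary profile solves
$$\Delta\Phi(\bar\rho)=0\ \text{ in }\Omega,\qquad\bar\rho=\alpha\ \text{ on }\partial\Omega .$$
We write $D=D(\bar\rho)$, $\chi=\bar\rho(1-\bar\rho)$ and $\sigma=D\chi$. A subscript $x$ means evaluation at $x/N$. Let $\nu_N$ be the product measure with densities $\bar\rho_x$, and set
$$\omega_x=\frac{\eta_x-\bar\rho_x}{\sqrt{\chi_x}},\qquad Y_N(\phi)=N^{-d/2}\sum_{x\in\Omega_N}\phi(x/N)\,\omega_x .$$

### 2.2 The minimum energy problem and its Riccati equation

On $L^2(\Omega)$, with Dirichlet conditions, define
$$\mathcal A\phi=D\sqrt\chi\,\Delta\psi,\qquad\Lambda\phi=-\chi^{-1/2}\operatorname{div}(\sigma\nabla\psi),\qquad\psi=\phi/\sqrt\chi .$$
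Then $\mathcal A=-\Lambda+\beta$, where
$$\beta\phi=-\chi^{-1/2}\nabla\sigma\cdot\nabla\psi,\qquad\beta+\beta^*=v:=\Delta\sigma/\chi .$$
The operator $\mathcal A$ is selfadjoint and negative in $L^2(\sigma^{-1}dx)$. Let $(\varphi_k)$ be an orthonormal eigenbasis of $\Lambda$, with eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$.

The linearized hydrodynamic equation with control $f$ is
$$\partial_tr=\Delta(Dr)+\operatorname{div}(\sqrt{2\sigma}f),\qquad r|_{\partial\Omega}=0,\qquad r(-\infty)=0 .$$
For $y=r/\sqrt\chi$ it reads $y'=\mathcal A^*y+Bf$, with $BB^*=2\Lambda$. In the state space $H^{-1}$ this is a system of the type studied in [1]. The least value of $\frac12\int_{-\infty}^0\|f\|^2dt$ needed to reach $y$ is $V_\infty(y)=\frac12\langle y,Q^{-1}y\rangle$, where
$$Q=\int_0^\infty e^{t\mathcal A^*}2\Lambda e^{t\mathcal A}dt=I+\mathcal C,\qquad\mathcal C=\int_0^\infty e^{t\mathcal A^*}v\,e^{t\mathcal A}dt .$$
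The operator $W=Q^{-1}$ solves the Riccati equation
$$\langle y,\mathcal AWy\rangle+\langle Wy,\Lambda Wy\rangle=0.\tag{2.1}$$

The integrand defining $\mathcal C$ has Hilbert–Schmidt norm $O(t^{-d/4}e^{-ct})$. So for $d\le3$ the operator $\mathcal C$ is Hilbert–Schmidt. Its eigenvalues $\mathsf c_j$ exceed $-1$, since $Q>0$.

Let $\gamma$ and $\gamma_Q$ be the laws of the centred Gaussian fields $Y$ with covariances $I$ and $Q$. They are equivalent, by the Feldman–Hájek theorem. The density $\mathsf F=d\gamma_Q/d\gamma$ is the limit in $L^1(\gamma)$ of
$$\mathsf F_m=(\det Q_m)^{-1/2}\exp\Big(\tfrac12|y|^2-\tfrac12\langle y,Q_m^{-1}y\rangle\Big),\qquad y=(Y(\varphi_k))_{k\le m},$$
where $Q_m=(\langle\varphi_k,Q\varphi_l\rangle)_{k,l\le m}$. Note that $\frac12\langle y,Q_m^{-1}y\rangle$ is the minimum of $V_\infty$ when the first $m$ coordinates are prescribed.

### 2.3 The method and the main results

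**Theorem 2.2.** *Assume Hypothesis 2.1 and $d\le3$.*

*(i) Under $\nu_N$, the pair $(Y_N,d\mu_N/d\nu_N)$ converges in finite-dimensional distributions to $(Y,\mathsf F(Y))$ under $\gamma$. Moreover*
$$\lim_{m\to\infty}\lim_{N\to\infty}\int\Big|\frac{d\mu_N}{d\nu_N}-\min\{\mathsf F_m(Y_N),m\}\Big|\,d\nu_N=0 .$$

*(ii) The relative entropy has a finite limit:*
$$\lim_{N\to\infty}H(\mu_N\,|\,\nu_N)=\frac12\sum_j\big(\mathsf c_j-\log(1+\mathsf c_j)\big).$$

*(iii) For every $\phi\in C(\overline\Omega)$, the law of $Y_N(\phi)$ under $\mu_N$ converges, with all its moments, to the centred Gaussian law of variance $\langle\phi,Q\phi\rangle$.*

**Remark 2.3.** The restriction on $d$ is necessary for $\mathsf F$ to exist. We have $\chi v=|\nabla\Phi(\bar\rho)|^2\,d^2\sigma/d\Phi^2$. The polynomial $\sigma(\rho)$ vanishes at $0$ and $1$, so it is not affine in $\Phi$. Hence $v\not\equiv0$ unless $\alpha$ is constant.

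Take $\phi\in C_c^\infty(\Omega)$ with $\int v\phi^2\neq0$. The identity $\mathcal A^*\mathcal C+\mathcal C\mathcal A=-v$ gives $\|\mathcal C(\phi e^{2\pi ik\cdot x})\|\ge c|k|^{-2}$ for $k\in\mathbb Z^d\setminus\{0\}$. For $d\ge4$, therefore, $\mathcal C$ is not Hilbert–Schmidt and $\gamma_Q\perp\gamma$.

There are two difficulties. First, far from equilibrium $\mathsf F$ need not lie in $L^2(\gamma)$. We use a weight built from a strict subsolution of (2.1), a choice suggested by the maximality theorem of [1].

Second, the available bound on the Dirichlet form of the density is of order
$$R:=1,\ \log N,\ N\qquad\text{for }d=1,2,3 .$$
For $d\ge2$ this gives no compactness. We therefore test the stationary equation against vectors having two derivatives. The errors are then negligible, and a Gårding inequality gives compactness.

The flow argument in Lemma 3.1(c) is that of [14]. Decomposition by degree is standard for exclusion processes [17], and a comparison with independent particles is used in equilibrium in [13]. The combination of a divergent energy with a bounded number of excitations is familiar from Bose gases [5].

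## 3 The auxiliary problem

From now on $d\le3$ and $N$ is large. Constants implicit in $\lesssim$ do not depend on $N$.

### 3.1 Notation and basic estimates

Extend $\bar\rho$ to $\mathbb R\times\mathbb T^{d-1}$, with bounded derivatives and values in a compact subset of $(0,1)$. Let $\nu$ be the corresponding product measure on the infinite cylinder. The symbols $E$, $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ and $L^*$ refer to $\nu$.

The letter $u$ denotes a function of the sites in $\Omega_N$. Since we only test against such functions, identities are understood after integrating out the other sites. We write $\partial$ for the set of sites or bonds within a fixed distance of the boundary.

Put $\bar c_b=E^{\rm res}c_b$. It differs from the $\nu$-average of $c_b$ over the outer sites by $O(1/N)$, and only on $\partial$. With our convention, $L=N^2\sum_b\bar c_b\nabla_b$.

The products $\omega_A=\prod_{x\in A}\omega_x$ form an orthonormal basis. We call $|A|$ the *degree* and write $\hat F(A)=E[F\omega_A]$. Set $a_x\omega_A=1_{x\in A}\,\omega_{A\setminus x}$. A *local family* $(F_x)$ is uniformly bounded, and $F_x$ depends on sites within a fixed distance of $x$.

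For a scalar function $\psi$, write $\psi_b=\psi_{x'}-\psi_x$. Let $E_b$ integrate out $\eta_x$ and $\eta_{x'}$. With $\bar\eta=\eta-\bar\rho$, expand
$$u=u_0+u_x\bar\eta_x+u_{x'}\bar\eta_{x'}+u_{xx'}\bar\eta_x\bar\eta_{x'},$$
where the coefficients do not depend on $\eta_x,\eta_{x'}$. Then $\nabla_bu=(\eta_x-\eta_{x'})\delta_bu$, where
$$\delta_bu=u_{x'}-u_x+\bar\rho_bu_{xx'}=E_b[\xi_bu],\qquad\xi_b=\zeta_{x'}-\zeta_x+\bar\rho_b\zeta_x\zeta_{x'},\qquad\zeta_x=\bar\eta_x/\chi_x .\tag{3.1}$$
Applying this to $Ju^2$ gives, for every function $J$,
$$|E[\xi_bJu^2]|\lesssim\|\delta_bu\|\,\|(|J|+|\delta_bJ|)u\|+E[|\delta_bJ|u^2].\tag{3.2}$$
Finally, with $r$ a large fixed integer, define
$$\mathcal D(u)=N^2\sum_b\|\delta_bu\|^2,\qquad\mathcal N(u)=\sum_x\|a_xu\|^2,\qquad\mathcal P(u)=\sum_{0<|x-z|\le r}\|a_xa_zu\|^2,$$
and $\|u\|_*^2=\mathcal D(u)+R\|u\|^2$.

The next lemma is proved in Appendix A.

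**Lemma 3.1.**

*(a) $\mathcal N(u)\lesssim\mathcal D(u)$, and $\sum_{x\in\partial}\|a_xu\|^2\lesssim N^{-2}\mathcal D(u)$.*

*(b) For centred local families $F,F'$ and any matrix $k$,*
$$\sum_z\Big\|\sum_xk(z,x)F_xu\Big\|^2\lesssim\|k\|^2\mathcal N(u)+\|k\|_{HS}^2\|u\|^2,$$
$$\Big|\sum_{x,z}k(z,x)E[F'_zF_xu^2]\Big|\lesssim\|k\|\mathcal N(u)+\|k\|_{HS}\|u\|\mathcal N(u)^{1/2}+\|u\|^2{\sum}'|k(z,x)| .$$
*Here $\sum'$ runs over the pairs with intersecting supports.*

*(c) Let $Z$ be the sum over $\Omega_N$ of a local family of degree at least two. Attach each monomial to its lexicographically last site, so that $Z=\sum_xF_x\zeta_x$. Fix a probability density $q\in C_c^\infty((0,1)^d)$ and $0<\varepsilon\le1/4$. Let $\zeta^\varepsilon_x$ be the average of $\zeta_{x+z}$ with weights proportional to $q(z/\varepsilon N)$. Then, uniformly in $\varepsilon$,*
$$\Big|E\Big[u^2\Big(Z-\sum_xF_x\zeta_x^\varepsilon\Big)\Big]\Big|\lesssim\varepsilon\mathcal D(u)+\varepsilon^{-1}R\|u\|^2 .$$
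*Moreover $|\langle u_1,Zu_2\rangle|\lesssim\|u_1\|_*\|u_2\|_*$.*

*(d) Let $p=RN^{1/20}$. If $\mathcal D(u)\lesssim R$, the part $u'$ of $u$ of degree at most $2p$ satisfies*
$$\mathcal D(u')\lesssim R,\qquad\mathcal P(u')+\sum_b\|(a_{x'}-a_x)u'\|^2\lesssim N^{-1/4}.$$

The gradient condition enters through the following lemma. Put $j_b=\bar c_b(\eta_x-\eta_{x'})$ and $\Theta=L^*1$. Let $\Delta_i^N$ be $N^2$ times the second difference in direction $i$.

**Lemma 3.2.** *There is a centred local family $(r_b)$ such that, for every $\psi$ vanishing outside $\Omega_N$,*
$$N^2\sum_b(j_b-Ej_b)\psi_b=\sum_{x\in\Omega_N,\,i}(h_{i,x}-Eh_{i,x})\Delta_i^N\psi_x+\sum_{b\in\partial}r_bN\psi_b,\tag{3.3}$$
$$N^2\sum_bE[j_b]\psi_b=\sum_xO(N^{-2})\psi_x+\sum_{b\in\partial}O(N^{-1})N\psi_b .\tag{3.4}$$
*The coefficients $\hat\Theta(A)$ are bounded, and they vanish if $A=\emptyset$ or $\operatorname{diam}A>r$. Outside $\partial$,*
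$$\hat\Theta(\{x\})=O(N^{-2}),\qquad\hat\Theta(\{x,x+z\})=v_z(x/N)+O(1/N),$$
*where $v_z=v_{-z}$ is continuous and $\sum_zv_z=v$.*

*Proof.* Replacing $\bar c_b$ by $c_b$ produces boundary terms of the stated form.

Summation by parts gives (3.3), except for terms $N^2(h_{1,x}-Eh_{1,x})\psi_b$ with $x$ on a face. Such an $h_{1,x}$ differs from a function of outer sites by finitely many currents across outer bonds. Integrating out the endpoints of these bonds gives a factor $O(1/N)$. So these terms also have the stated form.

The reflection of $h_i$ through the origin satisfies Hypothesis 2.1(ii) and has the same mean, so it equals $h_i$. Hence $Eh_{i,x}$ is a smooth function of $(x/N,1/N)$ which is even in $1/N$. It follows that $\sum_i\Delta_i^NEh_{i,x}=\Delta\Phi(\bar\rho)+O(N^{-2})$. This proves (3.4) and the estimate on $\hat\Theta(\{x\})=E[L\omega_x]$.

With $\ell=\log(\bar\rho/(1-\bar\rho))$ we have
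$$\Theta=N^2\sum_b\bar c_b(\varrho_b-1),\qquad\varrho_b:=\frac{\nu(\eta^b)}{\nu(\eta)}=1+\sinh(\ell_b)(\eta_x-\eta_{x'})+(\cosh\ell_b-1)(\eta_x-\eta_{x'})^2 .$$
Bonds not meeting $A$ contribute zero to $\hat\Theta(A)$, so we may sum over all bonds of the cylinder. Replacing $\bar c_b$ by $c_b$ costs $O(1)$ on $\partial$. A summation by parts in the $\sinh$ term then gives the bounds and the existence of $v_z$.

Let $\phi,\phi'$ be smooth and zero on $\partial\Omega$. Using (3.3) and (3.4) for the first identity, we obtain
$$\begin{aligned}LY_N(\phi)&=Y_N(\mathcal A\phi)+Y_N(\phi^N)+N^{-d/2}\sum_xF_x+o(1),\\N^2\sum_b\bar c_b\nabla_bY_N(\phi)\nabla_bY_N(\phi')&=2\langle\phi,\Lambda\phi'\rangle+N^{-d}\sum_xF'_x+o(1).\end{aligned}\tag{3.5}$$
Here $F$ is local of degree at least two, $F'$ is local and centred, and $\phi^N$ is bounded with $N^{-d}\sum_x(\phi^N_x)^2\to0$. Consequently
$$E[\Theta Y_N(\phi)^2]=E[L(Y_N(\phi)^2)]\to2\langle\phi,(\mathcal A+\Lambda)\phi\rangle=\langle\phi,v\phi\rangle .$$
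This identifies $\sum_zv_z$. ∎

### 3.2 The weight

Let $P$ be the projection onto $\varphi_1,\dots,\varphi_n$, and write $|y|_1^2=\langle y,\Lambda y\rangle$. For small $\theta>0$ set
$$W=\theta P\sigma P,\qquad M=P-W .$$
For $y=Py$ we have
$$\langle y,\mathcal AWy\rangle=-\theta\|\nabla(D\sqrt\chi\,y)\|^2-\theta\langle y,\beta P^\perp\sigma y\rangle .$$
The last term is $O(\theta\lambda_{n+1}^{-1/2}|y|_1^2)$. Also $|Wy|_1\le C\theta|y|_1$. We can therefore fix $\theta$ so that $\theta\sigma<1$ and, for all large $n$,
$$\mathsf q(y):=\langle y,\mathcal AWy\rangle+|Wy|_1^2\le-c|y|_1^2,\qquad|My|_1\le C|y|_1,\tag{3.6}$$
with $c,C$ independent of $n$.

From now on $y=\sum_{k\le n}y_k\varphi_k$ with $y_k=Y_N(\varphi_k)$, and
$$G=\tfrac14\langle y,My\rangle,\qquad\mathcal G=\{|y|\le\delta N^{d/2}\},\qquad K=K_0N^d1_{\mathcal G^c}.$$
For a linear map $X$ we write $Y_N(Xy)=\sum_ky_kY_N(X\varphi_k)$.

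A *remainder* is a finite sum of terms of the following types, with $\phi^N,F,F'$ as in (3.5):

- (R1) functions bounded by $o(1)(1+|y|^2)$;
- (R2) $y_kY_N(\phi^N)$;
- (R3) $N^{-d/2}y_k\sum_xF_x$;
- (R4) $N^{-d}\sum_xF'_x$ and $N^{-d}y_ky_l\sum_xF'_x$.

We have $|y|\lesssim N^{d/2}$ and $|\nabla_by|\lesssim N^{-d/2-1}$, so $\nabla_bG=O(1/N)$. Taylor's formula and (3.5) give, for fixed $t$,
$$e^{-tG}Le^{tG}=\frac t2Y_N(\mathcal AMy)+\frac{t^2}4|My|_1^2+\frac t2\operatorname{tr}(M\Lambda)+\text{remainder}.\tag{3.7}$$

### 3.3 A key energy estimate

**Proposition 3.3.** *For $n$ large, then $\delta$ small, then $K_0$ large, there are $c,C>0$ such that*
$$-\langle u,e^G(L-K)e^{-G}u\rangle\ge c\mathcal D(u)-CR\|u\|^2\qquad\text{for all }u.$$

*Proof.* Take $\|u\|=1$. Put
$$\mathcal E=N^2\sum_bE\big[e^{2G}\bar c_b(\nabla_b(e^{-G}u))^2\big],\qquad\mathcal Z=E[u^2|y|_1^2].$$
The product rule and (3.6) give
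$$-2\langle u,e^GLe^{-G}u\rangle=\mathcal E-E[u^2e^{-2G}L^*e^{2G}],\qquad\mathcal D(u)\le C(\mathcal E+\mathcal Z)+o(1),\tag{3.8}$$
with $C$ independent of $n$.

Fix a small $\varepsilon>0$. Call a function $Z$ *admissible* if, for $n\ge n(\varepsilon)$ and $\delta$ small,
$$|E[u^2Z]|\le C\varepsilon(\mathcal D(u)+\mathcal Z)+C'R+C'N^dE[u^21_{\mathcal G^c}],$$
with $C$ independent of $\varepsilon$ and $n$. By (3.6) and (3.8), it suffices to show that $e^{-2G}L^*e^{2G}-\mathsf q(y)$ is admissible.

**Step 1: remainders are admissible.** Lemma 3.1(a,b) gives
$$\||y|u\|^2+\Big\|N^{-d/2}\sum_xF'_xu\Big\|^2\lesssim1+\mathcal D(u).$$
It also gives $\|Y_N(\phi^N)u\|^2=o(1)(1+\mathcal D(u))$. This handles (R1) and (R2). Every remainder is $O(N^d)$, so its values on $\mathcal G^c$ may be changed by $O(N^d)$. On $\mathcal G$ we have $N^{-d/2}|y_k|\le\delta$, which handles (R4).

In (R3), replace $N^{-d/2}y_k$ by its truncation $t_k$ at the levels $\pm\delta$. Then $\|t_ku\|_*\lesssim(\delta+o(1))\|u\|_*$, and the last bound in Lemma 3.1(c) applies.

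**Step 2: small linear terms are admissible.** Suppose that each $X\varphi_k$ is smooth and $\|Xy\|_{H^{-1}}\le C\varepsilon|y|_1$. We claim that $Y_N(Xy)$ is admissible.

Solving a Dirichlet problem, write $\sqrt\chi\,Xy=-\operatorname{div}J$. Here $J$ is smooth, linear in $y$, and $\|J\|_{L^2}\le C\varepsilon|y|_1$. For $b=(x,x+e_i)$ put $J_b=N^{-d/2}J_i(x/N)$. Up to a term (R2),
$$Y_N(Xy)=N\sum_bJ_b(\zeta_{x'}-\zeta_x).$$
Up to a term (R3), this equals $N\sum_bJ_b\xi_b$. Since $\delta_bJ_b=O(N^{-d-1})$, the claim follows from (3.2).

**Step 3: $\Theta-\frac12\langle y,vy\rangle$ is admissible.** The part of $\Theta$ of degree one is $O(N^{d-2})$ outside $\partial$. By Lemma 3.1(a), its part on $\partial$ contributes $O(N^{(d-3)/2}\mathcal D(u)^{1/2})$.

By Lemma 3.1(c), the rest of $\Theta$ may be replaced by $\sum_xF_x\zeta_x^\varepsilon$. Up to a normalizing factor $1+o(1)$,
$$\zeta^\varepsilon_x=N^{-d/2}Y_N(\kappa^{x/N}),\qquad\kappa^s=\varepsilon^{-d}\chi^{-1/2}q((\cdot-s)/\varepsilon).$$
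The functions $\kappa^s$ form a compact family, so $\|P^\perp\kappa^s\|\le\varepsilon$ for large $n$. By Lemma 3.1(b) we may thus pass to $N^{-d/2}\sum_xF_x\langle\kappa^{x/N},y\rangle$.

The part of $F_x$ of degree at least two gives a term (R3). By Lemma 3.2, its part of degree one gives $\frac12Y_N(v\tilde y)$ and a term (R2), where $\tilde y(s)=\sqrt{\chi(s)}\langle\kappa^s,y\rangle$. We have $\|\tilde y-y\|_{L^2}\le C\varepsilon|y|_1$. So Step 2 applies to $v\tilde y-Pvy$, and $Y_N(Pvy)=\langle y,vy\rangle$.

**Step 4: conclusion.** We have
$$e^{-2G}L^*e^{2G}=\Theta+e^{-2G}Le^{2G}+N^2\sum_b\bar c_b(\varrho_b-1)(e^{2\nabla_bG}-1).$$
With $\psi=My/\sqrt\chi$, the last sum equals
$$N^{-d/2}\sum_b(N\ell_b)(N\psi_b)\,\bar c_b(\eta_x-\eta_{x'})^2+O(N^{d/2-1}|y|)+\text{(R1)} .$$
The error $N^{d/2-1}|y|$ is admissible, because $N^{d-2}\le R$.

Decompose $\bar c_b(\eta_x-\eta_{x'})^2$ by degree. Its mean is $2\sigma_x+O(1/N)$. This contributes $O(N^{d/2-1}|y|)$, since $\sigma\nabla\ell=\nabla\Phi(\bar\rho)$ is divergence free. The part of degree one gives $Y_N(2\chi^{-1/2}\nabla\sigma\cdot\nabla\psi)=-2Y_N(\beta My)$ and a term (R2). The rest is of type (R3).

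Step 2 applies to $X=P^\perp\beta M$. So, by (3.7) and Step 3, up to admissible terms,
$$e^{-2G}L^*e^{2G}=\langle y,\beta y\rangle-\langle y,(\Lambda+\beta)My\rangle+|My|_1^2=\mathsf q(y).\qquad∎$$

We now construct the auxiliary density. Let $f=d\mu_N/d\nu_N$.

**Proposition 3.4.** *There is $\tilde f$ with $0\le\tilde f\le f$ and $E[f-\tilde f]\le e^{-cN^d}$ such that $u_N=e^{-G}\tilde f/\|e^{-G}\tilde f\|$ satisfies*
$$\|e^{-G}(L^*-K)e^Gu_N\|\to0,\qquad\mathcal D(u_N)\lesssim R .$$

*Proof.* Let $f_j=(1+K-L^*)^{-j}f$. The resolvent preserves positivity and $L^*f=0$, so $f_j$ decreases with $j$. By Lemma B.1,
$$E[f_j-f_{j+1}]=E[Kf_{j+1}]\le E[Kf]\le e^{-cN^d}.$$
For $j\le N^{d+1}$ the norms $s_j=\|e^{-G}f_j\|$ decrease and lie between $e^{-CN^d}$ and $e^{CN^d}$. Hence $s_{j+1}\ge(1-C/N)s_j$ for some $j<N^{d+1}$. Take $\tilde f=f_{j+1}$. Then $(K-L^*)\tilde f=f_j-f_{j+1}$ and, by monotonicity,
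$$\|e^{-G}(f_j-f_{j+1})\|^2\le s_j^2-s_{j+1}^2\lesssim s_{j+1}^2/N .$$
The bound on $\mathcal D(u_N)$ follows from Proposition 3.3. ∎

## 4 The limit of the steady state

### 4.1 Fock space

Identify $L^2(\gamma)$ with the symmetric Fock space $\mathfrak F$ over $L^2(\Omega)$, so that $Y(\phi)=a(\phi)+a^*(\phi)$. For an operator $X$, let $d\Gamma(X)$ act as $\sum_iX_i$ on each tensor power, and let $aXa=\sum_{k,l}\langle\varphi_k,X\varphi_l\rangle a(\varphi_k)a(\varphi_l)$. Put $\mathcal N=d\Gamma(I)$ and $S=1+d\Gamma(-\Delta)$.

For $H=-\Delta$ or $H=\Lambda$ we have
$$\begin{aligned}\|d\Gamma(X)g\|&\le\max\{\|XH^{-1}\|,\|H^{-1/2}XH^{-1/2}\|\}\,\|d\Gamma(H)g\|,\\\|aXa\,g\|&\le\|H^{-1/2}XH^{-1/2}\|_{HS}\,\|d\Gamma(H)g\| .\end{aligned}\tag{4.1}$$
The first bound follows by separating $i=j$ from $i\ne j$ in $\sum\langle X_ig,X_jg\rangle$. The second is the Cauchy–Schwarz inequality. In particular $S$ and $S_\Lambda=1+d\Gamma(\Lambda)$ have equivalent graph norms. Both have compact inverses.

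Since $d\le3$, the operator $H^{-1/2}$ is in the Schatten class of order four. Thus the Hilbert–Schmidt norm in (4.1) is finite for bounded $X$. It tends to zero along any bounded sequence of operators $X$ converging weakly to zero.

The operator $\mathcal L=d\Gamma(\mathcal A)+\frac12ava$ is therefore defined on $\operatorname{Dom}S$. It acts on polynomials $\mathsf p$ in the variables $Y(\phi_j)$, $\phi_j\in\operatorname{Dom}\Lambda$, by
$$\mathcal L\mathsf p=\sum_jY(\mathcal A\phi_j)\,\partial_j\mathsf p+\sum_{j,k}\langle\phi_j,\Lambda\phi_k\rangle\,\partial_j\partial_k\mathsf p .\tag{4.2}$$
With $y_k=Y(\varphi_k)$, its conjugate $T=e^G\mathcal Le^{-G}$ is
$$T=\mathcal L-\sum_k(My)_k\,a(\Lambda\varphi_k)-\tfrac12Y(\mathcal AMy)+\tfrac14|My|_1^2-\tfrac12\operatorname{tr}(M\Lambda).\tag{4.3}$$
It satisfies $\|Tg\|\lesssim\|Sg\|$.

Embed $\ell^2(\Omega_N)$ isometrically in $L^2(\Omega)$ by sending the trigonometric eigenbasis of the discrete Dirichlet Laplacian to the corresponding eigenfunctions of $\Delta$. Corresponding eigenvalues of $\sum_i\Delta_i^N$ and $\Delta$ are comparable. Each site now has an annihilation operator $a_x$ on $\mathfrak F$, and we set $a_x=0$ outside $\Omega_N$.

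Identify $\omega_A$ with $\prod_{x\in A}a_x^*1$. Then $L^2(\nu_N)$ becomes the *hard core* subspace of $\mathfrak F$, and the two meanings of $a_x$ agree on it. On this subspace, multiplication by $\omega_x$ is
$$a_x+a_x^*+E[\omega_x^3]\,a_x^*a_x-a_x^*a_x^*a_x .\tag{4.4}$$
Consequently, for continuous $\phi$ and hard core $h$ of degree $O(p)$,
$$\|Y_N(\phi)h-Y(\phi)h\|=o(1)\,\|(1+\mathcal N)^{1/2}h\| .\tag{4.5}$$
Indeed, the sampled $\phi$ converges to $\phi$ in $L^2$. The last two terms of (4.4) contribute $O(N^{-d/2}\|\mathcal Nh\|)$, and $p=o(N^d)$.

### 4.2 Connection with the Gaussian generator

**Proposition 4.1.** *We have $\sup\{|\langle u_N,Tg\rangle|:\|Sg\|\le1\}\to0$.*

*Proof.* Let $u$ be the part of $u_N$ of degree at most $2p$. Since $\mathcal N(u_N)\lesssim R=o(p)$, we have $\|u_N-u\|\to0$. Lemma 3.1(d) applies to $u$, and gives $\langle u,Su\rangle\lesssim N^{7/4}$.

**Step 1: reduction.** We may assume that $g$ lies in the spectral subspace
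$$\mathcal N\le p,\qquad S\le N^{9/5}.\tag{4.6}$$
Indeed, $T$ changes the degree by at most two, so the part of $g$ of degree above $p$ contributes $o(1)$. For the part with $S>N^{9/5}$, use (4.1) to replace $v$ in $ava$ by an operator of finite rank, with arbitrarily small error. The resulting operator is bounded as a form by $S$. So this part contributes $O(N^{7/8-9/10})$.

A vector satisfying (4.6) lies in the Fock space over $\ell^2(\Omega_N)$. Let $g^\circ$ be its hard core projection. By Proposition 3.4, it suffices to prove
$$\langle u_N,e^G(L-K)e^{-G}g^\circ\rangle=\langle u_N,Tg\rangle+o(1).\tag{4.7}$$

Put $\mathsf a_x=a_x/\sqrt{\chi_x}$, $d_b=\mathsf a_{x'}-\mathsf a_x$ and $\tau^2=RN^{-d}$. Note that $p\tau^2\to0$ and $pN^{-d/2}\to0$. From $\|Sg\|\le1$ we get
$$\sum_b\|Nd_bg\|^2+\sum_{x\in\Omega_N,\,i}\|\Delta_i^N\mathsf a_xg\|^2+\sum_{b,b'}\|N^2d_bd_{b'}g\|^2+N\sum_{b\in\partial}\|Nd_bg\|^2\lesssim1 .\tag{4.8}$$
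The last term is bounded by the discrete trace inequality. The diagonal of the lattice Green function is $O(N^{-d}\sum_{0<|k|\le CN}|k|^{-2})=O(\tau^2)$. Hence, summing over $b$ and over the sites $z$ within a fixed distance of $b$,
$$\sum_{b,z}\big(\|a_zNd_bg\|^2+\|a_za_xg\|^2\big)\lesssim\tau^2 .\tag{4.9}$$

**Step 2: decomposition of $L$.** Let $\pi_b$ project onto the vectors with no particle at $x$ or $x'$. By (3.1), $\delta_bg^\circ$ is the hard core projection of $\pi_b(d_b+\bar\rho_b\mathsf a_x\mathsf a_{x'})g$. Since $L$ changes the degree by a bounded amount,
$$\langle u_N,Lg^\circ\rangle=N^2\sum_b\big\langle\bar c_bU_b,(d_b+\bar\rho_b\mathsf a_x\mathsf a_{x'})g\big\rangle,\tag{4.10}$$
where
$$U_b=E_b[(\eta_x-\eta_{x'})u]=\pi_bZ_bu,\qquad Z_b=\chi_x\mathsf a_x-\chi_{x'}\mathsf a_{x'}-\bar\rho_b .$$
By (3.1) and Lemma 3.1(a), $N^2\sum_b\|U_b+\bar\rho_bu\|^2\lesssim R$.

For a function $F$ write $F^-=\sum_{A\ne\emptyset}\hat F(A)\prod_{z\in A}a_z$. Put $C_b=E\bar c_b+\bar c_b^-$, so that $C_bZ_b=Ej_b+j_b^-$. By (4.4), multiplication by $\bar c_b$ is a normally ordered polynomial, bounded on hard core vectors. Its part without creators is $C_b$, and its part without annihilators is $C_b^*$. Therefore
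$$\bar c_bU_b=-\bar\rho_bC_b^*u+j_b^-u+C_b(\pi_b-1)Z_bu+\sum_za_z^*w_{b,z}.\tag{4.11}$$
Each $w_{b,z}$ is a bounded combination of local polynomials applied to $U_b+\bar\rho_bu$ or to vectors $\bar\rho_ba_{z'}u$. The same is true of $\bar c_bU_b+\bar\rho_bC_b^*u$. Thus
$$N^2\sum_{b,z}\|w_{b,z}\|^2+N^2\sum_b\|\bar c_bU_b+\bar\rho_bC_b^*u\|^2\lesssim R .\tag{4.12}$$

The first term of (4.11) contributes $\langle u,\mathcal Vg\rangle$ to (4.10), where $\mathcal V$ is a multilinear polynomial in the annihilators which does not depend on $u$. Taking $u=1$ shows that $\mathcal V=\Theta^-$.

By (4.9) and (4.12), the sum of the other three terms, paired with $\bar\rho_b\mathsf a_x\mathsf a_{x'}g$, contributes $O(\sqrt R\,\tau)$. So does the fourth term paired with $d_bg$. For the third term, use the identity
$$(\pi_b-1)Z_bu=-\sqrt{\chi_x\chi_{x'}}\,d_b^*a_xa_{x'}u+\bar\rho_b(1-\pi_b)u .$$
By (4.8) and (4.9), its pairing with $d_bg$ contributes $O(\mathcal P(u)^{1/2}+\sqrt R\,\tau)$. We have shown that
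$$\langle u_N,Lg^\circ\rangle=N^2\sum_b\langle j_b^-u,d_bg\rangle+\langle u,\Theta^-g\rangle+o(1).\tag{4.13}$$

**Step 3: the first term of (4.13).** Apply (3.3) with $\psi_x=\mathsf a_xg$. The boundary terms are $O(\sqrt R/N)$ by Lemma 3.1(a). The terms of $h_{i,x}^-$ of degree at least two give $O(\mathcal P(u)^{1/2})$.

The coefficients of degree one of $h_{i,x}$ add up to $D_x\sqrt{\chi_x}+O(1/N)$. By Lemma 3.1(d) we may replace each $a_zu$ by $a_xu$. The result is $\langle u,d\Gamma(\mathcal A_N)g\rangle+o(1)$, where $\mathcal A_N=D\sqrt\chi\sum_i\Delta_i^N\chi^{-1/2}$.

On frequencies $o(N)$, both norms of $\mathcal A_N-\mathcal A$ appearing in (4.1) tend to zero. For the lower order terms this follows by compactness. For the principal term, approximate $D$ uniformly by trigonometric polynomials which are even in $x_1$. For these, multiplication on the lattice and in the continuum coincide at such frequencies. The proof of (4.1) only involves the frequencies present in $g$, so we may replace $\mathcal A_N$ by $\mathcal A$.

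**Step 4: the second term of (4.13).** By (3.4) and (4.8), the part of $\Theta^-$ of degree one contributes $O(N^{d/2-2})$.

The matrices $\hat\Theta(\{x,z\})$ are bounded operators converging weakly to $v$. By (4.1), the part of degree two contributes $\frac12\langle u,ava\,g\rangle+o(1)$.

For the part of degree $m\ge3$, let $\mathsf G_s=(s-\sum_i\Delta_i^N)^{-1}$ and take $s=N^{9/5}/p$. Apply the Cauchy–Schwarz inequality with weight $\mathsf G_0^{-1}$ in two variables and $\mathsf G_s^{-1}$ in the others. On the subspace (4.6) we have $d\Gamma(\mathsf G_s^{-1})\lesssim N^{9/5}$. So the squared norm of this part, applied to $g$, is at most
$$C\|\mathsf G_0\|_{HS}^2\Big(N^{9/5}\max_x\mathsf G_s(x,x)\Big)^{m-2}.$$
Here $\|\mathsf G_0\|_{HS}$ is bounded. The bracket is $O(N^{-1/5}\log N)$ for $d=2,3$, and $O(N^{-1/10}\sqrt p)$ for $d=1$. Hence
$$\langle u_N,Lg^\circ\rangle=\langle u,\mathcal Lg\rangle+o(1).$$

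**Step 5: the weight.** We have
$$e^GL(e^{-G}g^\circ)=Lg^\circ+(e^GLe^{-G})\,g^\circ+N^2\sum_b\bar c_b(e^{-\nabla_bG}-1)\nabla_bg^\circ .\tag{4.14}$$

Treat the second term by (3.7) with $t=-1$. By Lemma 3.1(b), multiplication by $y_k$ or by $N^{-d/2}\sum_xF'_x$ is bounded by $C(1+\mathcal N)^{1/2}$, and it changes the degree by a bounded amount. So the terms (R1) and (R2) contribute $o(1)$. The terms (R4) and $K\lesssim N^{-d/2}|y|^3$ contribute $O(N^{-d/2}\sqrt p)$. Since $\mathcal D(g^\circ)\lesssim1$, we have $\|y_kg^\circ\|_*^2\lesssim p$. By Lemma 3.1(c), the terms (R3) contribute $O(N^{-d/2}p)$. By (4.5), what is left gives the last three terms of (4.3).

In the third term of (4.14), write
$$e^{-\nabla_bG}-1=-\tfrac12\langle My,\nabla_by\rangle+O\big(N^{-d-2}(1+|y|^2)\big).$$
The error contributes $O(N^{-1}\|(1+|y|)u_N\|)=O(\sqrt R/N)$. With $\psi^k=\varphi_k/\sqrt\chi$ and $w_k=(My)_ku$, the main part is
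$$-\tfrac12N^{-d/2}\sum_{k,b}N\psi_b^k\,\big\langle\bar c_b(\eta_x-\eta_{x'})^2w_k,\,N\delta_bg^\circ\big\rangle .$$
Here $\|w_k\|^2\lesssim p$ and $\mathcal N(w_k)\lesssim p^2$.

Write $\bar c_b(\eta_x-\eta_{x'})^2=2\sigma_x+O(1/N)+F_b$, with $F_b$ centred. Let $E'_b$ integrate out the support of $F_b$. Then
$$\langle F_bw_k,\delta_bg^\circ\rangle=\langle F_b(1-E_b')w_k,\delta_bg^\circ\rangle+\langle F_bE_b'w_k,(1-E_b')\delta_bg^\circ\rangle .$$
By (4.8) and (4.9), $F_b$ therefore contributes $O(N^{-d/2}p+\sqrt p\,\tau)$. The term $O(1/N)$ contributes $O(\sqrt p/N)$. Replacing $\delta_bg^\circ$ by $d_bg$ costs $O(\sqrt p\,\tau)$.

A summation by parts now gives $-\sum_k\langle w_k,a(\Lambda\varphi_k)g\rangle+O(\sqrt p/N)$. By (4.5), this is the remaining term of (4.3), and (4.7) follows. ∎

### 4.3 Compactness and proof of the main theorem

**Lemma 4.2.** *For $n$ large there are $c,C>0$ such that*
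$$-\langle w,TS_\Lambda^{-1}w\rangle\ge c\|w\|^2-C\|S_\Lambda^{-1/2}w\|^2\qquad\text{for all }w\in\mathfrak F .$$

*Proof.* Write $T=T_0+T_1$, where
$$T_1=d\Gamma(\beta-P\beta P)+\tfrac12a(v-PvP)a-\tfrac12Y(P^\perp\beta My).$$
Then $T_0=e^G\mathcal L_ne^{-G}-d\Gamma(\Lambda P^\perp)$, where $\mathcal L_n=\langle y,\mathcal A\nabla_y\rangle+\operatorname{tr}(\Lambda\nabla_y^2)$ acts on the first $n$ coordinates.

In these coordinates $e^{2G}\gamma$ has density proportional to $e^{-\langle y,Wy\rangle/2}$. Integration by parts gives
$$-\langle h,e^G\mathcal L_ne^{-G}h\rangle=E_\gamma\big|\nabla_yh-\tfrac12hMy\big|_1^2-\tfrac12E_\gamma[(\mathsf q(y)+C_n)h^2].$$
By (3.6), $-\langle h,T_0h\rangle\ge c\langle h,S_\Lambda h\rangle-C_n'\|h\|^2$, with $c$ independent of $n$.

The operator $e^G\mathcal L_ne^{-G}$ is a quadratic polynomial in $a(\varphi_k),a^*(\varphi_k)$, $k\le n$. Each of its monomials shifts $S_\Lambda$ by a constant. Hence $S_\Lambda^{1/2}T_0S_\Lambda^{-1/2}-T_0$ is bounded. Taking $h=S_\Lambda^{-1/2}w$ proves the inequality for $T_0$, with $c$ independent of $n$.

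It remains to show that
$$\|T_1g\|\le\varepsilon_n\|S_\Lambda g\|+C_n\|S_\Lambda^{1/2}g\|,\qquad\varepsilon_n\to0 .$$
For the first two terms of $T_1$ this follows from (4.1), because $\beta$ is of first order. For the third, condition on $y$ and put $\phi=P^\perp\beta My$. Then $\|\phi\|\le C|y|_1$ and $\|\Lambda^{-1/2}\phi\|\le C\lambda_{n+1}^{-1/2}|y|_1$. The bound $\|Y(\phi)h\|\le2\|a(\phi)h\|+\|\phi\|\|h\|$ gives
$$\|Y(P^\perp\beta My)g\|^2\le C\big\langle g,\,|y|_1^2\big(1+\lambda_{n+1}^{-1}d\Gamma(\Lambda P^\perp)\big)g\big\rangle .$$
We conclude by using $|y|_1^2\le4d\Gamma(\Lambda P)+C_n$. ∎

*Proof of Theorem 2.2.* Fix $n$ so large that Proposition 3.3 and Lemma 4.2 hold. We have $0\le M\le(1-\theta\min\sigma)P$. Apply Bernstein's inequality along a finite net of directions in $\mathbb R^n$. For $\delta$ small it gives $\epsilon>0$ such that
$$\sup_NE[e^{(2+\epsilon)G}1_{\mathcal G}]<\infty .\tag{4.15}$$
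Fix $\delta$ so that this and Proposition 3.3 hold, and then fix $K_0$.

**Step 1: strong convergence.** Take any subsequence along which $u_N$ converges weakly in $\mathfrak F$, with limit $u$. By Proposition 4.1, $\langle u,Tg\rangle=0$ for all $g\in\operatorname{Dom}S$. Apply Lemma 4.2 to $w=u_N-u$. Its left side tends to zero by Proposition 4.1, and $S_\Lambda^{-1/2}$ is compact. Hence $u_N\to u$ strongly and $\|u\|=1$.

For a polynomial $\mathsf p$ in finitely many variables $Y(\varphi_k)$, (4.5) gives $\mathsf p(Y_N)\to\mathsf p(Y)$ in $\mathfrak F$. So $\|u_N-\mathsf p(Y_N)\|\to\|u-\mathsf p(Y)\|$, and the limit can be made arbitrarily small. By the central limit theorem for $\nu_N$, the pair $(Y_N,u_N)$ converges in law to $(Y,u)$. In particular $u\ge0$, and $z:=E_\gamma[ue^G]$ is positive.

**Step 2: identification.** Let $(\phi_j)$ be the eigenfunctions of $\mathcal A$, and let $\mathsf p$ be a polynomial in the $Y(\phi_j)$. Then $e^G\mathsf p\in\operatorname{Dom}S$, so $E_\gamma[ue^G\mathcal L\mathsf p]=0$.

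By (4.2), $\mathcal L$ sends each non-constant monomial to a negative multiple of itself plus terms of lower degree. These equations therefore determine all moments of the probability measure $z^{-1}ue^G\gamma$. The moments of $\gamma_Q$ satisfy the same equations, because $\mathcal A^*Q+Q\mathcal A+2\Lambda=0$. Thus $ue^G=z\mathsf F$. Together with $\|u\|=1$ this determines $u$, so the whole sequence converges.

**Step 3: return to $\mu_N$.** By (4.15) and Hölder's inequality, $u_Ne^G1_{\mathcal G}$ is bounded in $L^s(\nu_N)$ for some $s>1$. Its mean therefore tends to $z$.

Put $f^\flat=\tilde f1_{\mathcal G}$. By Proposition 3.4 and Lemma B.1, we have $0\le f^\flat\le f$ and $E[f-f^\flat]\le e^{-cN^d}$. It follows that $\|e^{-G}\tilde f\|\to1/z$. So $f^\flat$ is bounded in $L^s(\nu_N)$, and $(Y_N,f)$ converges in law to $(Y,\mathsf F)$.

By uniform integrability, the inner limit in (i) is $E_\gamma|\mathsf F-\min\{\mathsf F_m,m\}|$. This tends to zero, which proves (i).

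Since $f\le e^{CN^d}$, we have $E[f\log f]-E[f^\flat\log f^\flat]\to0$. The bound in $L^s$ gives $E[f^\flat\log f^\flat]\to E_\gamma[\mathsf F\log\mathsf F]$, which is the series in (ii).

Finally, $Y_N(\phi)=O(N^{d/2})$, and all its moments under $\nu_N$ are bounded. The same two estimates on $f^\flat$ give (iii). ∎

## 5 An example: nonlinear diffusion between two reservoirs

Take constant densities $\alpha_\pm$ on the two faces, and the rates of [9, 10]:
$$c_b=1+\kappa(\eta_{x-e_i}+\eta_{x+2e_i}),\qquad\kappa>-\tfrac12 .$$
Hypothesis 2.1 holds with
$$h_i=\eta_0+\kappa(\eta_0\eta_{-e_i}+\eta_0\eta_{e_i}-\eta_{-e_i}\eta_{e_i}),\qquad\Phi(\rho)=\rho+\kappa\rho^2 .$$
For $\kappa\ne0$ the equations for the correlation functions are not closed. Theorem 2.2 applies for all $\alpha_\pm\in(0,1)$. The function $\Phi(\bar\rho)$ is affine in $x_1$, and
$$\chi v=\frac{(\Phi(\alpha_+)-\Phi(\alpha_-))^2}{1+2\kappa\bar\rho}\;\frac d{d\rho}\Big(1-2\rho+\frac{2\kappa\rho(1-\rho)}{1+2\kappa\rho}\Big)\Big|_{\rho=\bar\rho}.$$

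For $\kappa=0$ we have the simple exclusion process. Then $\nu_N$ is exactly the product of the marginals of $\mu_N$, and
$$\mathcal C=-(\alpha_+-\alpha_-)^2\chi^{-1/2}(-\Delta)^{-1}\chi^{-1/2}.$$
By Theorem 2.2(ii), the Shannon entropies satisfy
$$\mathcal S(\mu_N)-\mathcal S(\nu_N)\longrightarrow\tfrac12\operatorname{tr}\big(\log(I+\mathcal C)-\mathcal C\big),\qquad d=1,2,3 .$$
For $d=1$ this is the Gaussian correction predicted in [7].

## Appendix

### A Proof of Lemma 3.1

**(a)** Exchange $\eta_x$ with the nearest site on a face, using nearest neighbour exchanges along the segment joining them. Each intermediate permutation changes $\nu$ by a bounded factor, because $\ell$ has bounded variation along the segment. The function $u$ does not depend on the outer site. Hence $\|a_xu\|^2$ is at most a constant times the length of the segment times the sum of $\|\delta_bu\|^2$ along it. Now sum over $x$.

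**(b)** Let $E_x$ and $E'_z$ integrate out the supports of $F_x$ and $F'_z$. Split $F_xu=F_x(1-E_x)u+F_xE_xu$. Since $F_x$ is centred,
$$\sum_x\|F_x(1-E_x)u\|^2+\sum_x\|E_x(F_xu)\|^2\lesssim\mathcal N(u).$$
For disjoint supports, $\langle F_xE_xu,F_z'E_z'u\rangle=\langle E_z'(F_z'u),E_x(F_xu)\rangle$. So
$$\Big|\sum_{x,z}k(z,x)\langle F_xE_xu,F_z'E_z'u\rangle\Big|\lesssim\|k\|\mathcal N(u)+\|u\|^2{\sum}'|k(z,x)| .$$
Applied to $k^*k$, this proves the first inequality for the part $F_xE_xu$. For the other part it is immediate. For the second inequality, expand into four terms and apply the Cauchy–Schwarz inequality to the three not covered by the last display.

**(c)** Join $0$ to each $z\in[0,\varepsilon N)^d$ by a lattice path in this box which stays within bounded distance of the segment. Average the unit flows along these paths with the weights defining $\zeta^\varepsilon$. The resulting flow $\mathsf f$ satisfies $|\mathsf f(b)|\lesssim(1+|b|)^{1-d}$. The matrix $k(b,z)=N^{-1}\mathsf f(b-z)$ therefore has
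$$\|k\|\lesssim\varepsilon,\qquad\|k\|_{HS}^2\lesssim R .$$
Put $J_b=\sum_zk(b,z)F_z$. By the lexicographic choice, $F_z$ does not depend on the endpoints of $b$ when $k(b,z)\neq0$. We have
$$Z-\sum_zF_z\zeta_z^\varepsilon=-N\sum_bJ_b\xi_b+\sum_bN\bar\rho_b\,J_b\,\zeta_x\zeta_{x'} .$$
Estimate the first sum by (3.2) and the first inequality of (b). Estimate the second sum by the second inequality of (b), in which $\sum'$ vanishes. This proves the first assertion.

For $\varepsilon=1/4$, part (b) also bounds $|E[u^2\sum_xF_x\zeta_x^\varepsilon]|$ by $C\|u\|_*^2$. The second assertion follows by polarization.

**(d)** Let $s_b=E_b(a_{x'}-a_x)$. By (3.1), each of $\mathcal D(u)$ and $N^2\sum_b\|s_bu\|^2$ is bounded by a constant times the other plus $C\mathcal N(u)$. The operator $s_b$ lowers the degree by exactly one. Hence
$$\mathcal D(u')+N^2\sum_b\|s_bu'\|^2\lesssim R .$$

Fix a site $z$. Across a bond $b$ not containing $z$, the function $w\mapsto\|a_za_wu'\|$ changes by at most $\|a_zs_bu'\|$. It vanishes outside $\Omega_N$.

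For $0<|w-z|\le r$, send a flow as in (c) from $w$ to a box of side $N$ outside the slab. Choose the direction $\pm e_1$ pointing away from $z$. Use paths that start with a step in this direction and are monotone in it. The flow then avoids $z$, and it is $O((1+|b-z|)^{1-d})$. By the Cauchy–Schwarz inequality,
$$\|a_za_wu'\|^2\lesssim\log N\sum_b(1+|b-z|)^{2-d}\|a_zs_bu'\|^2 .$$
If $|A|\le2p$, then $\sum_{z\in A}(1+|b-z|)^{2-d}$ is $O(pN)$, $O(p)$, $O(p^{2/3})$ for $d=1,2,3$. Summing over $z$ gives $\mathcal P(u')\lesssim N^{-3/10}\log N$ in each case. Finally,
$$\|(a_{x'}-a_x)u'\|^2=\|s_bu'\|^2+2\|a_xa_{x'}u'\|^2.\qquad∎$$

### B An exponential law of large numbers

We use the one-block and two-blocks estimates [15, Chapter 5] in the following form. Let $h$ be local, with translates $h_z$ and Bernoulli mean $\tilde h(\rho)$. Let $\eta^{\varepsilon N}(x)$ be the density in the box of radius $\varepsilon N$ around $x$. For every $A>0$,
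$$\lim_{l\to\infty}\limsup_{\varepsilon\to0}\limsup_{N\to\infty}\sup_{\substack{\|u\|=1\\\mathcal D(u)\le AN^d}}E\Big[u^2N^{-d}\sum_{x\in\Omega_N}\Big|\operatorname*{av}_{|z-x|\le l}h_z-\tilde h(\eta^{\varepsilon N}(x))\Big|\Big]=0.\tag{B.1}$$
These are local estimates. They require only that the exchange Dirichlet form of $u^2\nu_N$, relative to the uniform measure, be $O(N^{d-2})$. This holds because $\bar\rho$ is smooth. Sites within distance $\varepsilon N$ of the boundary contribute $O(\varepsilon)$.

**Lemma B.1.** *For $\phi\in C(\overline\Omega)$ and $\delta>0$ there is $c>0$ such that, for large $N$,*
$$\mu_N\big(|Y_N(\phi)|>\delta N^{d/2}\big)\le e^{-cN^d}.$$

*Proof.* Let $(\psi_k,\mathsf l_k)$ be the normalized Dirichlet eigenpairs of $-\Delta$, and let $\Pi_m$ project onto the first $m$ eigenfunctions. Put
$$z_k=N^{-d}\sum_x\psi_k(x/N)\bar\eta_x,\qquad\Psi=\sum_{k\le m}\frac{z_k^2}{\mathsf l_k},\qquad U=\sum_{k\le m}\frac{z_k\psi_k}{\mathsf l_k}.$$
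By Lemma 3.2, uniformly in $\eta$,
$$L\Psi=2N^{-d}\sum_{x,i}\big(h_{i,x}-\Phi(\bar\rho_x)\big)\,\partial_i^2U(x/N)+o(1).$$
For large $N$, the quantities $\Psi$, $\|\partial_i^2U\|_{L^2}$ and $|L\Psi|$ are bounded by a constant independent of $m$.

Fix $A,\epsilon>0$, and let $\|u\|=1$ and $\mathcal D(u)\le AN^d$. Put $w=\eta^{\varepsilon N}-\bar\rho$. By (B.1), for a small $\varepsilon$ independent of $m$, we may replace $L\Psi$ and $\Psi$ by
$$-2\langle\Pi_mw,\Phi(\bar\rho+w)-\Phi(\bar\rho)\rangle\qquad\text{and}\qquad\|\Pi_mw\|_{H^{-1}}^2 ,$$
with arbitrarily small errors in $L^1(u^2\nu)$. For fixed $\varepsilon$, the profiles $w$ approach a compact subset of $L^2$. So $\Pi_mw-w$ is uniformly small for large $m$. Since $\Phi'$ is bounded below by a positive constant, there is $c_0>0$, independent of $A$ and $\epsilon$, such that
$$E[u^2(L\Psi+c_0\Psi)]\le\epsilon\qquad\text{for }m\text{ large and then }N\text{ large}.\tag{B.2}$$

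Choose $t$ with $e^{-c_0t}\le\epsilon$. For the stationary process,
$$\Psi(\eta_t)=e^{-c_0t}\Psi(\eta_0)+I+\mathsf M,\qquad I=\int_0^te^{-c_0(t-s)}(L\Psi+c_0\Psi)(\eta_s)\,ds .$$
Here $\mathsf M$ is the final value of a martingale with jumps $O(N^{-d-1})$ and jump rate $O(N^{d+2})$. By Bernstein's inequality, $\mathbb P(\mathsf M>\epsilon)\le e^{-cN^d}$.

Since $|\Theta|\lesssim N^d$, we have $\langle u,Lu\rangle\le CN^d-c\mathcal D(u)$ whenever $\|u\|=1$. Given $\vartheta>0$, use (B.2) with $A$ a large multiple of $\vartheta$. The Feynman–Kac formula and the bound $f\le e^{CN^d}$ give
$$\mathbb E\,e^{\vartheta N^dI}\le\exp\big\{N^d(C+Ct+\vartheta\epsilon/c_0)\big\}.$$
For large $\vartheta$ it follows that $\mathbb P(I>2\epsilon/c_0)\le e^{-N^d}$.

Thus $\mu_N(\Psi>C\epsilon)$ is exponentially small for every large $m$. Since $\epsilon$ is arbitrary, each $z_k$ is exponentially concentrated at zero. Approximating $\phi/\sqrt\chi$ in $L^2$ by finite combinations of the $\psi_k$ completes the proof. ∎
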